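\documentclass[12pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathsf E}
\newcommand{\Prob}{\mathsf P}
\newcommand{\tp}{\mathsf T}
\DeclarePairedDelimiter{\norm}{\|}{\|}
\newlist{steps}{enumerate}{1}
\setlist[steps]{label=\textbf{Step \arabic*:},wide=0pt}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Superdiffusion in long-range correlated flows\\ with a mean drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
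\maketitle

\begin{abstract}
We study a tracer in a steady incompressible Gaussian flow with a nonzero mean and with correlations that decay like $|x|^{-\alpha}$. Perturbation theory predicts superdiffusion for $\alpha<1$ and ordinary diffusion for $\alpha>1$. We prove this prediction in every dimension $d\ge2$, for every strength of the disorder and every positive molecular diffusivity.

For $\alpha<1$ the centered position converges to a fractional Brownian motion with Hurst parameter $1-\alpha/2$. To leading order, it is the integral of the velocity fluctuations along a straight line. For $\alpha>1$ the limit is Brownian, also in the range $1<\alpha\le2$, where the usual finite P\'eclet number condition fails. Without molecular diffusion, we prove the fractional weak-disorder limit that Komorowski and Ryzhik derived formally in 2007.

The proofs combine Young estimates for the large scales of the flow with a Gaussian variance inequality for the small ones.
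\end{abstract}

\section{Introduction}

A solute carried through a heterogeneous porous medium often spreads faster than Fick's law allows. A standard explanation is that the velocity field has {\it long-range correlations} \cite{KB,BG}. The basic model is the equation
\begin{equation}\label{e:sde}
 dX_t=\bigl(v+\delta F(X_t)\bigr)\,dt+\sqrt{2\kappa}\,dW_t,\qquad X_0=0,
\end{equation}
in $\R^d$. Here $v\ne0$ is the mean velocity, $F$ is a centered stationary random field, $\delta$ is the strength of the disorder and $\kappa$ is the molecular diffusivity.

Suppose that the covariance of $F$ decays like $|x|^{-\alpha}$. To first order in $\delta$, one may replace $F(X_t)$ by $F(vt)$. The correlations of this process are integrable for $\alpha>1$, which suggests diffusive behavior. For $\alpha<1$ they are not, and perturbative calculations going back to Koch and Brady \cite{KB} predict that the variance of $X_t$ grows like $t^{2-\alpha}$. At fixed $\delta$ the replacement is hard to justify. The tracer leaves the line $\R v$ by an unbounded distance, and $F(X_t)$ then bears little relation to $F(vt)$.

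One group of rigorous results concerns \textbf{weak disorder}, with $\kappa=0$ and $\delta\to0$. For rapidly mixing fields, Kesten and Papanicolaou \cite{KP} obtained a Brownian limit at times of order $\delta^{-2}$. For $\alpha<1$, Komorowski and Ryzhik \cite{KR1} argued formally that a fractional Brownian motion appears at times of order $\delta^{-1/H}$, where $H=1-\alpha/2$. They confirmed this time scale by moment bounds, and in \cite{KR2} they proved a fractional limit for a regularized version of the problem.

A second group concerns \textbf{fixed disorder}. Homogenization theory gives a Brownian limit for incompressible fields with a square integrable stationary stream matrix \cite{Oel,KLO}. This finite P\'eclet number condition requires $\alpha>2$. Shear flows can be solved explicitly \cite{AM,HM}. For $v=0$ and $\alpha\le2$ there are superdiffusive bounds \cite{KO,TV}, and sharp results at $\alpha=2$ \cite{CHT,ABK}. For $v\neq0$ and $\alpha\le 2$, we know of no earlier scaling limit at fixed disorder for general Gaussian flows, such as isotropic ones.

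Our starting point is an idea of Benning, Nourdin and Peccati \cite{BNP}, who study residual networks with long-range dependent weights. They regard the network as an equation driven by the accumulated noise. That driver converges in a H\"older space of exponent above $1/2$, so the stability of Young equations identifies the limit. In \eqref{e:sde}, the coordinate along $v$ takes the place of the depth, and the line integrals of $F$ take the place of the accumulated weights.

\paragraph*{Our contributions}
\begin{enumerate}
\item \textbf{The fractional limit at fixed disorder.} For $\alpha<1$, $\kappa>0$ and any $\delta>0$, Theorem~\ref{t:main} shows that
\[
 X_t=vt+\delta\int_0^tF(vs)\,ds+o(t^\nu)\quad\text{almost surely, for some }\nu<H.
\]
Hence $T^{-H}(X_{Tt}-vTt)$ converges to a fractional Brownian motion. Its covariance is the one given by first-order perturbation theory and does not depend on $\kappa$.

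\item \textbf{Sharpness of the threshold.} For $\alpha>1$, Theorem~\ref{t:diff} gives a Brownian limit. A mean drift of any size thus moves the threshold for superdiffusion from $\alpha=2$ to $\alpha=1$. At $\alpha=1$ we obtain variance growth $T\log T$ for isotropic flows.

\item \textbf{The limit of Komorowski and Ryzhik.} Theorem~\ref{t:weak} proves their weak-disorder limit for Gaussian fields, with no regularization and in H\"older topology. Incompressibility is not needed for this result.

\item \textbf{A variance inequality.} At fixed disorder, Young's estimate controls only the scales that exceed the tracer's deviation from the line. For the others we prove Theorem~\ref{t:var}, which bounds the feedback of the field on the trajectory at any strength of the disorder.
\end{enumerate}

\begin{remark}[Related methods]
The sewing argument comes from \cite{Young,Gub}, and equations driven by averaged fields from \cite{CG}. Fractional limits for time-dependent noise were obtained in \cite{FK,GLS}. We also use Lagrangian stationarity \cite{PS}, forward and backward martingales \cite{LZ}, and Gaussian integration by parts, known in turbulence as the Furutsu--Novikov formula \cite{Nov}. Once the variance is under control, the proof of the Brownian limit follows the martingale approximation method \cite{KLO,KT}. It uses a Nash bound, in the spirit of \cite{Toth}.
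\end{remark}

\section{Scaling limits of the tracer}

In this section we specify the flow and state the three limit theorems. Expectations, and the norms $\norm{\cdot}_p$ of $L^p(\Prob)$, average over both the flow and the thermal noise. Matrices carry the Frobenius norm.

\begin{definition}[Tracer]
Let $d\ge2$, $v\in\R^d\setminus\{0\}$, $\delta>0$ and $\kappa\ge0$. Let $F\colon\R^d\to\R^d$ be a centered stationary Gaussian field with covariance
\[
 R(x)\coloneqq\E[F(x)F(0)^\tp]=\int_{\R^d}e^{ik\cdot x}\hat R(k)\,dk,
\]
and let $W$ be an independent standard Brownian motion. For the solution $X$ of \eqref{e:sde}, set
\[
 Y_t\coloneqq X_t-vt,\qquad Z_t\coloneqq\int_0^tF(vs)\,ds.
\]
\end{definition}

\begin{assumption}[Power-law spectrum]\label{a:spec}
There is $\alpha>0$ such that, for every $N$,
\[
 |\hat R(k)|\le C_N|k|^{\alpha-d}(1+|k|)^{-N}.
\]
Moreover, $|k|^{d-\alpha}\hat R(k)-\Gamma(k/|k|)\to0$ as $k\to0$, where $\Gamma$ takes values in the real symmetric matrices and is not almost everywhere zero.
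\end{assumption}

Under this assumption $F$ has smooth realizations of at most linear growth, so \eqref{e:sde} has a unique global solution. At fixed disorder we need one more condition.

\begin{assumption}[Incompressibility and regularity]\label{a:inc}
We have $\nabla\cdot F=0$. The function $\hat R$ is smooth on $\R^d\setminus\{0\}$, and for all $n,N$,
\[
 |\nabla^n\hat R(k)|\le C_{n,N}|k|^{\alpha-d-n}(1+|k|)^{-N}.
\]
\end{assumption}

\begin{example}[Isotropic flow]\label{ex:iso}
Let $a\ge0$ be a Schwartz function with $a(0)>0$. Both assumptions hold for
\[
 \hat R(k)=a(|k|)\,|k|^{\alpha-d}\bigl(\mathrm{Id}-kk^\tp/|k|^2\bigr).
\]
The case $d=\alpha=2$ includes the curl of the mollified Gaussian free field.
\end{example}

\begin{definition}[Limit process]
For $\alpha\in(0,1)$ let
\[
 H\coloneqq1-\frac\alpha2,\qquad
 \Sigma\coloneqq\int_{\R^d}|k|^{\alpha-d}\,\Gamma\Bigl(\frac{k}{|k|}\Bigr)\frac{4\sin^2(k\cdot v/2)}{(k\cdot v)^2}\,dk.
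\]
We write $B^{H,\Sigma}$ for the fractional Brownian motion in $\R^d$ with covariance $\frac12(t^{2H}+s^{2H}-|t-s|^{2H})\Sigma$.
\end{definition}

\begin{mdframed}
\begin{theorem}[Fractional limit at fixed disorder]\label{t:main}
Let Assumptions~\ref{a:spec} and~\ref{a:inc} hold with $\alpha\in(0,1)$. Fix $\delta,\kappa>0$ and put
\[
 \mu\coloneqq\max\Bigl\{\tfrac12+H\bigl(H-\tfrac12\bigr),\ 2-\tfrac1H\Bigr\}<H.
\]
\begin{enumerate}[label=\upshape(\roman*)]
\item For every $\eta>0$ and $T\ge1$ we have $\norm{Y_T-\delta Z_T}_2\le C_\eta T^{\mu+\eta}$.
\item There is $\nu<H$ such that $\norm{\sup_{t\le T}|Y_t-\delta Z_t|}_2\le CT^\nu$ for $T\ge1$, and $Y_t-\delta Z_t=o(t^\nu)$ almost surely as $t\to\infty$.
\item As $T\to\infty$, we have $T^{-2H}\E[Y_TY_T^\tp]\to\delta^2\Sigma$ and
\[
 (T^{-H}Y_{Tt})_{t\in[0,1]}\overset d\to\delta B^{H,\Sigma}\quad\text{in }C([0,1],\R^d).
\]
\end{enumerate}
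\end{theorem}
\end{mdframed}

\begin{proof}[Sketch of the proof]
Suppose we know that $Y_t$ is at most of order $t^\gamma$ for some $\gamma<1$, and split $F$ into dyadic scales $\ell$. For $\ell>T^\gamma$, Young's estimate lets us replace the trajectory by the line. For the smallest scales, Theorem~\ref{t:var} applies directly. For the intermediate ones, we first shift the field so that it is evaluated slightly behind the tracer. The shifted value is almost uncorrelated with everything the tracer meets later, and Theorem~\ref{t:var} becomes much stronger. Together these bounds lower $\gamma$ by a fixed amount, until it reaches $H$.
\end{proof}

\begin{mdframed}
\begin{theorem}[Diffusive and critical regimes]\label{t:diff}
Let Assumptions~\ref{a:spec} and~\ref{a:inc} hold, and fix $\delta,\kappa>0$.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $\alpha>1$, then $T^{-1}\E[Y_TY_T^\tp]$ converges to a matrix $D\ge2\kappa\,\mathrm{Id}$, and $(T^{-1/2}Y_{Tt})_{t\in[0,1]}$ converges in distribution in $C([0,1],\R^d)$ to a Brownian motion with covariance $D$.
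\item If $\alpha=1$, then $\bigl|\norm{Y_T}_2-\delta\norm{Z_T}_2\bigr|\le C\sqrt T$. In Example~\ref{ex:iso} this gives $\E|Y_T|^2\sim c\,\delta^2T\log T$, with $c>0$ independent of $\delta$ and $\kappa$.
\end{enumerate}
\end{theorem}
\end{mdframed}

\begin{mdframed}
\begin{theorem}[Weak disorder without molecular diffusion]\label{t:weak}
Let Assumption~\ref{a:spec} hold with $\alpha\in(0,1)$, let $\kappa=0$, and put $T=\delta^{-1/H}$. Then for every $\beta\in(0,H)$, as $\delta\to0$,
\[
 (Y_{Tt})_{t\in[0,1]}\overset d\to B^{H,\Sigma}\quad\text{in }C^\beta([0,1],\R^d).
\]
\end{theorem}
\end{mdframed}

\section{Discussion}

\subsection{The phase diagram}

For the isotropic flow of Example~\ref{ex:iso} and any $\delta,\kappa>0$, the theorems give the following picture.
\begin{center}
\begin{tabular}{lll}
Correlations & Order of $\E|Y_T|^2$ & Scaling limit\\ \hline
$0<\alpha<1$ & $T^{2-\alpha}$ & fractional Brownian motion\\
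$\alpha=1$ & $T\log T$ & not determined here\\
$\alpha>1$ & $T$ & Brownian motion
\end{tabular}
\end{center}
In the first line the randomness of the limit comes entirely from the flow. Indeed, by Theorem~\ref{t:main}(ii), two tracers with independent thermal noises in the same flow stay within $o(t^\nu)$ of each other, while both deviate from $vt$ on the scale $t^H$. The last line includes the curl of the planar free field, which is superdiffusive when $v=0$ \cite{TV,CHT}.

\subsection{Scope of the results}

At fixed disorder we use Gaussianity, incompressibility and $\kappa>0$ in an essential way. When $\kappa=0$, a tracer that starts on a closed streamline stays bounded, so that $Y_t$ is of order $t$. We do not claim that the exponent $\mu$ is optimal, and at $\alpha=1$ we determine only the growth of the variance.

\section{Young estimates and additive functionals}

This section collects the general tools. The first two are deterministic. We write $[y]_\beta$ for the $\beta$-H\"older seminorm of a path $y$.

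\begin{lemma}[Dyadic sewing]\label{l:sew}
Let $\theta>1$. Suppose that elements $\Xi_{s,t}$ of a Banach space satisfy
\[
 |\Xi_{s,t}-\Xi_{s,u}-\Xi_{u,t}|\le A(t-s)^\theta\quad\text{for }u=\tfrac{s+t}2.
\]
Then the sums of $\Xi$ over the dyadic partitions of $[s,t]$ converge, and the limit differs from $\Xi_{s,t}$ by at most $A(t-s)^\theta/(1-2^{1-\theta})$.
\end{lemma}
\begin{proof}
Passing from $2^n$ to $2^{n+1}$ intervals changes the sum by at most $2^{n(1-\theta)}A(t-s)^\theta$.
\end{proof}

\begin{corollary}[Young stability]\label{c:young}
Let $\beta\in(\frac12,1)$ and let $V\colon[0,1]\times\R^d\to\R^d$ be continuous. Put $a_{s,t}(x)=\int_s^tV(r,x)\,dr$ and $z_t=a_{0,t}(0)$, and suppose that
\begin{equation}\label{e:lip}
 |a_{s,t}(x)-a_{s,t}(x')|\le\varepsilon|t-s|^\beta|x-x'|\qquad\text{for }|x|,|x'|\le\rho.
\end{equation}
There is $c=c(\beta)$ such that, if $c\varepsilon\le\frac12$ and $2[z]_\beta<\rho$, every solution of $\dot y=V(t,y)$, $y_0=0$, on $[0,1]$ satisfies $[y-z]_\beta\le2c\varepsilon[z]_\beta$.
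\end{corollary}
\begin{proof}
Work on $[0,\tau]$, where $\tau$ is the first time at which $|y|=\rho$, or $1$ if there is none. For $\Xi_{s,t}=a_{s,t}(y_s)$ the defect in Lemma~\ref{l:sew} equals $a_{u,t}(y_s)-a_{u,t}(y_u)$. It is at most $\varepsilon[y]_\beta(t-s)^{2\beta}$, and the dyadic sums converge to $y_t-y_s$. Also $|a_{s,t}(y_s)-a_{s,t}(0)|\le\varepsilon[y]_\beta(t-s)^\beta$, because $|y_s|\le[y]_\beta$. Hence $[y-z]_\beta\le c\varepsilon[y]_\beta$. This gives $[y]_\beta\le2[z]_\beta<\rho$, so $\tau=1$, and the claim follows.
\end{proof}

For the rest of the section, let Assumptions~\ref{a:spec} and~\ref{a:inc} hold and let $\kappa>0$. We absorb $\delta$ into $F$, so that $\delta=1$. Write $b=v+F$, $\tau_xF=F(x+\cdot)$ and
\[
 I_t(f)\coloneqq\int_0^tf(X_s)\,ds.
\]
A {\it stationary field} is a field of the form $f(x)=G(\tau_xF)$ with $G$ measurable.

\begin{lemma}[Stationarity]\label{l:stat}
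For each $s\ge0$, the field $\omega_s\coloneqq\tau_{X_s}F$ has the law of $F$ and is independent of the whole path $W$. Consequently,
\[
 (\omega_s,\ W_{s+\cdot}-W_s,\ X_{s+\cdot}-X_s)\overset d=(F,W,X).
\]
The stationary Markov process $(\omega_s)_{s\ge0}$ is ergodic.
\end{lemma}
\begin{proof}
Fix the path $W$, and let $\Phi_F$ map the starting point of \eqref{e:sde} to the position at time $s$. This is a volume-preserving diffeomorphism with $\Phi_F(x)=x+\Phi_{\tau_xF}(0)$, and its inverse satisfies the same identity. Let $p$ be a probability density and $G$ a bounded function. Averaging over $F$ alone,
\begin{align*}
 \E G(\omega_s)&=\E\int p(x)\,G(\tau_{\Phi_F(x)}F)\,dx
 =\E\int p(\Phi_F^{-1}(y))\,G(\tau_yF)\,dy\\
 &=\E\Bigl[G(F)\int p\bigl(y+\Phi_F^{-1}(0)\bigr)\,dy\Bigr]=\E G(F).
\end{align*}
This proves the first claim, and the second follows from uniqueness for \eqref{e:sde}. Given $F$, the variable $X_1$ has a positive density. An invariant set of $(\omega_s)$ is therefore invariant under translations. It is trivial because a Gaussian field with a spectral density is ergodic.
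\end{proof}

\begin{lemma}[Divergences]\label{l:div}
For every smooth stationary vector field $U$ and $p\ge2$,
\[
 \norm[\Big]{\sup_{t\le T}|I_t(\nabla\cdot U)|}_p\le C_p\sqrt{T/\kappa}\,\norm{U(0)}_p.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{l:stat}, $W^*_r=W_{T-r}-W_T$ is a Brownian motion independent of $\omega_T$. The path $X^*_r=X_{T-r}-X_T$ solves $dX^*=-(v+\omega_T(X^*))\,dr+\sqrt{2\kappa}\,dW^*$. Thus
\[
 M_t=\int_0^tU(X_r)\cdot dW_r,\qquad M^*_t=\int_0^tU(X_{T-r})\cdot dW^*_r
\]
are It\^o integrals in the forward and the backward filtration, respectively. The Riemann sums of $\int_0^tU(X)\cdot dW$ with right and with left endpoints differ in the limit by the quadratic covariation. This gives
\[
 -(M^*_T-M^*_{T-t})-M_t=\sqrt{2\kappa}\,I_t(\nabla\cdot U).
\]
Apply the Burkholder--Davis--Gundy inequality to $M$ and $M^*$, and use stationarity.
\end{proof}

Lemma~\ref{l:div} makes no use of the mean drift. The next result does. It is useful because its error term involves only the {\it deviation} of the tracer from the line.

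\begin{mdframed}
\begin{theorem}[Variance inequality]\label{t:var}
Let $f=\chi*F$, where $\chi$ is a finite signed measure whose total variation has finite moments of all orders. Put
\[
 K(x)\coloneqq\E[f(x)\cdot f(0)],\qquad Q(x)\coloneqq\E[F(x)f(0)^\tp].
\]
Then for all $T>0$,
\[
 \Bigl|\norm{I_T(f)}_2^2-2\int_0^T(T-u)\,\E K(X_u)\,du\Bigr|
 \le\sqrt{\frac{2T}\kappa}\,\norm{I_T(f)}_2\int_0^T\norm{Q(X_u)-Q(vu)}_2\,du.
\]
\end{theorem}
\end{mdframed}

\section{Proofs}

The relation $\lesssim$ hides constants that may depend on the model and on the exponents in the statement, but not on times or scales. Except in the proof of Theorem~\ref{t:weak}, we keep the convention $\delta=1$.

Choose a smooth even function $\varphi$ that equals $1$ on $\{|k|\le\frac12\}$ and $0$ on $\{|k|\ge1\}$. Set
\[
 m_1(k)=1-\varphi(k),\qquad m_\ell(k)=\varphi(\ell k/2)-\varphi(\ell k)\quad\text{for }\ell=2,4,8,\dots.
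\]
Let $F_\ell$ be the image of $F$ under the Fourier multiplier $m_\ell$, so that $F=\sum_\ell F_\ell$. All sums over $\ell$ run over powers of two. Write $K_\ell$ and $Q_\ell$ for the covariances in Theorem~\ref{t:var} with $f=F_\ell$.

Call $\gamma\in(\frac12,1)$ {\it admissible} if $\norm{Y_t}_2\lesssim t^\gamma$ for $t\ge1$. The technical lemmas are proved in Section~\ref{s:tech}, using only Section~4.

\subsection{Proof of Theorem~\ref{t:var}}

\begin{steps}
\item \textbf{Integration by parts.} Fix a coordinate $i$. Let $Q_i$ be the $i$-th column of $Q$, and let $K_i(x)=\E[f^i(x)f^i(0)]$. By the Cameron--Martin theorem, the weight $\exp(\theta f^i(0)-\theta^2K_i(0)/2)$ replaces $F$ by $F+\theta Q_i$ and $f^i$ by $f^i+\theta K_i$. The field $Q_i$ is smooth and bounded. By Girsanov's theorem, adding $\theta Q_i$ to the drift on $[0,t]$ amounts to using the weight
\[
 \mathcal E_\theta=e^{\theta M_t-\theta^2\langle M\rangle_t/2},\qquad M_t=\frac1{\sqrt{2\kappa}}\int_0^tQ_i(X_r)\cdot dW_r.
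\]
Therefore
\[
 \E\bigl[e^{\theta f^i(0)-\theta^2K_i(0)/2}I_t(f^i)\bigr]=\E\bigl[\mathcal E_\theta\,\bigl(I_t(f^i)+\theta I_t(K_i)\bigr)\bigr].
\]
Both weights are differentiable in $L^2$ at $\theta=0$, and $I_t(f^i)\in L^2$ by stationarity. Differentiating and summing over $i$ yields
\begin{equation}\label{e:ibp}
 \E[f(0)\cdot I_t(f)]=\int_0^t\E K(X_u)\,du+\frac1{\sqrt{2\kappa}}\,\E\Bigl[I_t(f)\cdot\int_0^tQ(X_r)^\tp dW_r\Bigr].
\end{equation}

\item \textbf{Subtracting the line.} Abbreviate $I_t=I_t(f)$. We have
\[
 \norm{I_T}_2^2=2\int_0^T\E[f(X_s)\cdot(I_T-I_s)]\,ds.
\]
By Lemma~\ref{l:stat} we may apply \eqref{e:ibp} from time $s$ onward. The difference to be estimated therefore equals
\[
 \sqrt{\frac2\kappa}\int_0^T\E\Bigl[(I_T-I_s)\cdot\int_s^TQ(X_r-X_s)^\tp dW_r\Bigr]ds.
\]
The term $I_s$ is known at time $s$ and contributes nothing. Moreover, $\E[I_T\mid W]=0$ by Lemma~\ref{l:stat}, so $I_T$ is orthogonal to every Wiener integral with a deterministic integrand. We may thus replace $Q(X_r-X_s)$ by
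\[
 \Delta_{s,r}=Q(X_r-X_s)-Q(v(r-s)).
\]
By the stochastic Fubini theorem, the difference equals
\[
 \sqrt{\frac2\kappa}\;\E\Bigl[I_T\cdot\int_0^T\Bigl(\int_0^r\Delta_{s,r}\,ds\Bigr)^\tp dW_r\Bigr].
\]
The integrand is adapted, and its $L^2$ norm is at most $\int_0^T\norm{Q(X_u)-Q(vu)}_2\,du$. The Cauchy--Schwarz inequality and It\^o's isometry complete the proof.\qed
\end{steps}

\subsection{Proof of Theorem~\ref{t:main}}

Let $\gamma\in[H,1)$ be admissible. By Lemma~\ref{l:ball}, $\gamma=1-\alpha/4$ is one such exponent. Let $T\ge1$, take $0<\eta<1-\gamma$, and write $Z_T^\ell=\int_0^TF_\ell(vs)\,ds$.

\begin{steps}
\item \textbf{Large scales: sewing in $L^2$.} Define
\[
 \Xi_{s,t}=\int_s^tF_\ell\bigl(X_s+v(r-s)\bigr)\,dr.
\]
Then $\Xi_{0,T}=Z_T^\ell$, and the dyadic sums over $[0,T]$ converge almost surely to $I_T(F_\ell)$. Let $t-s=2h$. By Lemma~\ref{l:stat}, the defect in Lemma~\ref{l:sew} has the law of
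\[
 \xi(0)-\xi(Y_h),\qquad\text{where }\xi(y)=\int_h^{2h}F_\ell(vr+y)\,dr.
\]
By Lemma~\ref{l:block}, the first two derivatives of $\xi$ have $L^2$ norm $\lesssim\min\{h,\sqrt h\}\,\ell^{-(1+\alpha)/2}$. Lemma~\ref{l:disp} then bounds the defect in $L^2$ by a constant times $\ell^{-(1+\alpha)/2}h^{1/2+\gamma+\eta}$, both for $h\ge1$ and for $h\le1$. Since $\frac12+\gamma>1$, Lemma~\ref{l:sew} gives
\begin{equation}\label{e:large}
 \norm{I_T(F_\ell)-Z_T^\ell}_2\lesssim\ell^{-(1+\alpha)/2}\,T^{1/2+\gamma+\eta}.
\end{equation}

\item \textbf{Small scales.} Lemma~\ref{l:shift} with $h=0$ gives
\begin{equation}\label{e:small}
 \norm{I_T(F_\ell)}_2\lesssim\sqrt T\,\ell^{H-1/2}+\sqrt T\,\ell^{\gamma-\alpha}.
\end{equation}

\item \textbf{Intermediate scales: looking behind the tracer.} Let $h=\ell^{1+\eta'}$ with $\eta'>0$ small, and put $g=F_\ell(\cdot-vh)$. Lemma~\ref{l:shift} with $N$ large gives $\norm{I_T(g)}_2\lesssim\sqrt T\,\ell^{H-1/2}$. By stationarity, the same bound holds for $\int_0^Tg(X_{s+h})\,ds$. Furthermore,
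\[
 g(X_{s+h})-F_\ell(X_s)=F_\ell(X_s+Y_{s+h}-Y_s)-F_\ell(X_s)\overset d=F_\ell(Y_h)-F_\ell(0).
\]
By Lemmas~\ref{l:block} and~\ref{l:disp}, this has $L^2$ norm $\lesssim\ell^{-1-\alpha/2}h^{\gamma+\eta'}$. Since $1+\alpha/2=\alpha+H$, a suitable choice of $\eta'$ yields
\begin{equation}\label{e:mid}
 \norm{I_T(F_\ell)}_2\lesssim\sqrt T\,\ell^{H-1/2}+T\,\ell^{\gamma-\alpha-H+\eta}.
\end{equation}

\item \textbf{Summing the scales.} For $\ell>T^\gamma$, the bounds \eqref{e:large} add up to a constant times $T^{1/2+\gamma(H-1/2)+\eta}$.

There are $O(1+\log T)$ scales $\ell\le T^\gamma$. For each of them, $\norm{Z_T^\ell}_2$ and the first terms in \eqref{e:small} and \eqref{e:mid} are $\lesssim T^{1/2+\gamma(H-1/2)}$. Put $\ell_*=T^{1/(2H)}$. If $\ell\le\ell_*$, we use \eqref{e:small}, whose second term is at most $\sqrt T\max\{1,\ell_*^{\gamma-\alpha}\}$. If $\ell>\ell_*$, we use \eqref{e:mid}. As $\gamma-\alpha-H<0$, its second term is at most
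\[
 T^{1+\eta}\ell_*^{\gamma-\alpha-H}=T^{1/2+\eta}\ell_*^{\gamma-\alpha}.
\]
Finally, $Y_T=I_T(F)+\sqrt{2\kappa}\,W_T$. Since $\eta$ can be taken arbitrarily small, we have proved that for every $\eta>0$,
\begin{equation}\label{e:boot}
 \norm{Y_T-Z_T}_2\lesssim T^{\phi(\gamma)+\eta},\qquad
 \phi(\gamma)\coloneqq\frac12+\max\Bigl\{\gamma\Bigl(H-\frac12\Bigr),\frac{\gamma-\alpha}{2H}\Bigr\}.
\end{equation}

\item \textbf{Iteration.} We have $\phi(H)=\mu$ and
\[
 H-\mu=\min\Bigl\{\Bigl(H-\frac12\Bigr)(1-H),\ \frac{(1-H)^2}H\Bigr\}>0.
\]
Both slopes in $\phi$ are smaller than one, so $\phi(\gamma)\le\gamma-(H-\mu)$ for $\gamma\ge H$. By Lemma~\ref{l:line}, $\norm{Z_T}_2\lesssim T^H$. Hence \eqref{e:boot} shows that $\max\{H,\gamma-(H-\mu)/2\}$ is admissible whenever $\gamma$ is. After finitely many iterations, $H$ is admissible. Now \eqref{e:boot} with $\gamma=H$ is assertion (i).

\item \textbf{Conclusion.} Put $e_t=I_t(F)-Z_t$ and fix $\eta<H-\mu$. Both $I(F)$ and $Z$ have stationary increments, with $L^2$ norms $\lesssim|t-s|^H$. For $I(F)$ this follows from Step 5 if $|t-s|\ge1$, and from the triangle inequality otherwise. Together with (i), this gives for $s,t\le T$ and $\theta\in(\frac1{2H},1)$
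\[
 \norm{e_t-e_s}_2\lesssim\min\{|t-s|^H,T^{\mu+\eta}\}\le|t-s|^{\theta H}\,T^{(1-\theta)(\mu+\eta)}.
\]
As $\theta H>\frac12$, Kolmogorov's criterion yields $\norm{\sup_{t\le T}|e_t|}_2\lesssim T^{\nu'}$, where
\[
 \nu'=\theta H+(1-\theta)(\mu+\eta)\in(\tfrac12,H).
\]
The Brownian term is of order $\sqrt T$. Assertion (ii) follows for any $\nu\in(\nu',H)$, using the Borel--Cantelli lemma along $T=2^n$. Assertion (iii) follows from (ii) and Lemma~\ref{l:line}.\qed
\end{steps}

\subsection{Proof of Theorem~\ref{t:diff}}

We use only the upper bounds on $\hat R$ and its derivatives, and these survive if $\alpha$ is decreased. We may therefore assume $\alpha<2$. The exponent $\gamma=1-\alpha/4$ is admissible by Lemma~\ref{l:ball}.

\subsubsection{Proof of (i): The Brownian limit}

\begin{steps}
\item \textbf{Large scales are negligible.} Since $\gamma<1<\alpha$, Lemma~\ref{l:shift} gives $\norm{I_t(F_\ell)}_2\lesssim\sqrt t\,\ell^{(1-\alpha)/2}$ for all $t>0$. Interpolating with the $L^4$ bound in Lemma~\ref{l:ball}, we find $p>2$ and $c>0$ such that $\norm{I_t(F_\ell)}_p\lesssim\sqrt t\,\ell^{-c}$. Stationarity and Kolmogorov's criterion yield
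\begin{equation}\label{e:tail}
 \norm[\Big]{\sup_{t\le T}|I_t(F_\ell)|}_2\lesssim\sqrt T\,\ell^{-c}.
\end{equation}
In particular, $\norm{Y_t}_2\lesssim\sqrt t$. The same holds with $(v,F)$ replaced by $(-v,-F)$.

\item \textbf{A Liouville property.} Let $\Psi$ be a square integrable stationary vector field with mean zero. Suppose that, in the sense of distributions, $\Psi$ is curl-free and $\kappa\nabla\cdot\Psi=b\cdot\Psi$. We claim that $\Psi=0$.

Write $\Psi=\nabla\psi$. Then $\kappa\Delta\psi-b\cdot\nabla\psi=0$, so $\psi$ is smooth by elliptic regularity. Let $\lambda$ be the trace of the spectral measure of $\Psi$. It has no atom at zero, by ergodicity. As $\Psi$ is curl-free,
\begin{equation}\label{e:sublin}
 \E|\psi(x)-\psi(y)|^2\le\int\min\{|x-y|^2,4|k|^{-2}\}\,\lambda(dk)=o(|x-y|^2)
\end{equation}
as $|x-y|\to\infty$.

Let $X^1,X^2$ be two tracers with drift $-b$ and independent thermal noises, started at $0$. By It\^o's formula, $\psi(X^1_t)-\psi(X^2_t)$ is a continuous martingale. By Lemma~\ref{l:stat} and the ergodic theorem, its bracket divided by $t$ converges to $\sigma^2=4\kappa\,\E|\Psi(0)|^2$. The martingale central limit theorem \cite[Theorem 7.1.4]{EK} gives
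\begin{equation}\label{e:clt}
 t^{-1/2}\bigl(\psi(X^1_t)-\psi(X^2_t)\bigr)\overset d\to\mathcal N(0,\sigma^2).
\end{equation}

We now use the Nash bound: a diffusion with generator $\kappa\Delta+b'\cdot\nabla$, where $b'$ is smooth, bounded and divergence-free, has transition density at most $C_d(\kappa t)^{-d/2}$ \cite{CL}. This bound also holds for the drift $-b$. Indeed, on any ball $-b$ agrees with a compactly supported divergence-free field, and the diffusion does not explode.

Let $B_t$ be the ball with center $-vt$ and radius $\Lambda\sqrt t$. By Step 1, $\Prob(X^i_t\notin B_t)\lesssim\Lambda^{-2}$. By the Nash bound, conditional independence given $F$, and \eqref{e:sublin},
\[
 \E\bigl[|\psi(X^1_t)-\psi(X^2_t)|^2\,\mathbf 1_{\{X^1_t,X^2_t\in B_t\}}\bigr]
 \lesssim t^{-d}\int_{B_t}\int_{B_t}\E|\psi(x)-\psi(y)|^2\,dx\,dy=o(t)
\]
for fixed $\Lambda$. So the left-hand side of \eqref{e:clt} tends to zero in probability. Hence $\sigma=0$, which proves the claim.

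\item \textbf{A dense set of fields.} Let $\mathcal P$ be the set of scalar stationary fields $g$ such that $g(0)$ is a polynomial in finitely many values of $F$. These fields are smooth, and all their derivatives have all moments. With $(\mathbf e_i)$ the standard basis, consider the span of
\[
 \text{the constant vectors},\qquad(\partial_jg)\mathbf e_i-(\partial_ig)\mathbf e_j,\qquad\kappa\nabla g+bg\qquad(g\in\mathcal P).
\]
This span is dense among the square integrable stationary vector fields. To see this, let $\Psi$ be orthogonal to it. Then $\Psi$ has mean zero. Integrate the last orthogonality relation, for the translates of $g$, against a test function $\zeta$. This gives
\[
 \E\Bigl[g(0)\int\Psi(x)\cdot\bigl(\kappa\nabla\zeta(x)+b(x)\zeta(x)\bigr)\,dx\Bigr]=0.
\]
Polynomials are dense in every $L^q$ with $q<\infty$, so $\kappa\nabla\cdot\Psi=b\cdot\Psi$. In the same way, the second family shows that $\Psi$ is curl-free. By Step 2, $\Psi=0$.

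\item \textbf{Martingale approximation.} Fix $\varepsilon>0$ and a coordinate $i$. By \eqref{e:tail}, we can choose $L$ so that the scales $\ell>L$ contribute at most $\varepsilon\sqrt T$ to $\norm{\sup_{t\le T}|I_t(F^i)|}_2$. By Lemma~\ref{l:block}, $\sum_{\ell\le L}F_\ell^i$ is the divergence of a smooth stationary field. Approximate that field by Step 3, and note that the first two families are divergence-free. We obtain $g_i\in\mathcal P$ and a smooth stationary field $U$ such that
\[
 \sum_{\ell\le L}F^i_\ell=\kappa\Delta g_i+b\cdot\nabla g_i+\nabla\cdot U,\qquad\norm{U(0)}_2\le\varepsilon.
\]
Define the martingale
\[
 N^i_t=\sqrt{2\kappa}\int_0^t\bigl(\mathbf e_i-\nabla g_i(X_s)\bigr)\cdot dW_s.
\]
By It\^o's formula,
\[
 Y^i_t-N^i_t=g_i(X_t)-g_i(0)+I_t(\nabla\cdot U)+\sum_{\ell>L}I_t(F^i_\ell).
\]
The variables $\sup_{n\le t\le n+1}|g_i(X_t)|$ are identically distributed and belong to $L^4$, again by It\^o's formula. Hence $\norm{\sup_{t\le T}|g_i(X_t)|}_2=o(\sqrt T)$. With Lemma~\ref{l:div} we get
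\begin{equation}\label{e:approx}
 \limsup_{T\to\infty}T^{-1/2}\norm[\Big]{\sup_{t\le T}|Y_t-N_t|}_2\le C\varepsilon.
\end{equation}
By ergodicity and \cite[Theorem 7.1.4]{EK}, $T^{-1/2}N_{T\cdot}$ converges to a Brownian motion with covariance
\[
 D^\varepsilon_{ij}=2\kappa\bigl(\mathbf e_i\cdot\mathbf e_j+\E[\nabla g_i(0)\cdot\nabla g_j(0)]\bigr).
\]
By \eqref{e:approx} and It\^o's isometry, the gradients $\nabla g_i(0)$ form a Cauchy family in $L^2$ as $\varepsilon\to0$. Thus $D^\varepsilon\to D\ge2\kappa\,\mathrm{Id}$, and \eqref{e:approx} transfers both the invariance principle and the covariance to $Y$.\qed
\end{steps}

\subsubsection{Proof of (ii): The critical case}

We have $R=\sum_\ell Q_\ell$ and $\gamma<\alpha=1$. Hence \eqref{e:along} gives
\[
 \int_0^\infty\norm{R(X_u)-R(vu)}_2\,du\lesssim\sum_\ell\ell^{\gamma-1}<\infty.
\]
Apply Theorem~\ref{t:var} with $f=F$, and note that $\norm{Z_T}_2^2=2\int_0^T(T-u)\operatorname{tr}R(vu)\,du$. With $x=\norm{I_T(F)}_2$ and $z=\norm{Z_T}_2$, we obtain
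\[
 |x^2-z^2|\lesssim T+\sqrt T\,x.
\]
Treating the cases $x\ge\sqrt T$ and $x<\sqrt T$ separately gives $|x-z|\lesssim\sqrt T$. The Brownian part of $Y_T$ is also of order $\sqrt T$.

In Example~\ref{ex:iso}, the integral of $\operatorname{tr}\hat R$ over the hyperplane $\{k\cdot v=w\}$ is bounded for $w$ away from zero. As $w\to0$, it is asymptotic to a positive multiple of $\log(1/|w|)$. Integrating against $4\sin^2(wT/2)/w^2$ gives $\norm{Z_T}_2^2\sim cT\log T$.\qed

\subsection{Proof of Theorem~\ref{t:weak}}

It suffices to treat $\beta\in(\frac12,H)$. The path $y_t=Y_{Tt}$ solves $\dot y=V(t,y)$ with $V(t,x)=\delta TF(vTt+x)$. As $\delta=T^{-H}$, the quantities in Corollary~\ref{c:young} are
\[
 a_{s,t}(x)=T^{-H}\int_{Ts}^{Tt}F(vr+x)\,dr,\qquad z_t=T^{-H}Z_{Tt}.
\]
Fix $\beta'\in(\beta,H)$. Summing the bounds of Lemma~\ref{l:block} over $\ell$ gives, for $n=1,2$,
\[
 \norm{\nabla^na_{s,t}(x)}_2\lesssim T^{-H}\min\bigl\{T|t-s|,(T|t-s|)^{1/2}\bigr\}\le T^{\beta'-H}|t-s|^{\beta'}.
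\]
By Gaussianity and Sobolev's inequality, the same bound holds for $\norm{\sup_{|x|\le\rho}|\nabla a_{s,t}(x)|}_p$, for any fixed $\rho$ and $p$. Apply Kolmogorov's criterion to $t\mapsto\nabla a_{0,t}$, with values in the continuous functions on the ball of radius $\rho$. It shows that the best constant $\varepsilon$ in \eqref{e:lip} tends to zero in probability for each $\rho$.

By Lemma~\ref{l:line}, $z$ converges in distribution to $B^{H,\Sigma}$ in $C^\beta$. In particular, $2[z]_\beta<\rho$ with probability close to one when $\rho$ is large, uniformly in $\delta\le1$. Corollary~\ref{c:young} now gives $[y-z]_\beta\to0$ in probability, which proves the theorem.\qed

\subsection{Technical lemmas}\label{s:tech}

\begin{lemma}[Dyadic blocks]\label{l:block}
Under Assumption~\ref{a:spec}, for all $n\ge0$, $p<\infty$ and $t>0$,
\[
 \norm{\nabla^nF_\ell(0)}_p\lesssim\ell^{-\alpha/2-n},\qquad
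 \norm[\Big]{\int_0^t\nabla^nF_\ell(vs)\,ds}_2\lesssim\sqrt t\,\ell^{(1-\alpha)/2-n}.
\]
Each component of $F_\ell$ is the divergence of a smooth stationary field $U$ with $\norm{U(0)}_p\lesssim\ell^{1-\alpha/2}$. If Assumption~\ref{a:inc} also holds, then for all $n,N$,
\begin{equation}\label{e:kernel}
 |\nabla^nK_\ell(x)|+|\nabla^nQ_\ell(x)|\lesssim\ell^{-\alpha-n}(1+|x|/\ell)^{-N}.
\end{equation}
\end{lemma}
\begin{proof}
For $\ell\ge2$, the spectral density of $\nabla^nF_\ell$ is supported where $|k|\asymp1/\ell$ and is $\lesssim\ell^{d-\alpha-2n}$ there. Its total integral is $\lesssim\ell^{-\alpha-2n}$, and its integral over any hyperplane is $\lesssim\ell^{1-\alpha-2n}$. For $\ell=1$ the same bounds follow from the rapid decay of $\hat R$. The first two estimates follow from Gaussianity and the identity $\int_\R4\sin^2(wt/2)w^{-2}\,dw=2\pi t$. For the divergence representation, take $U=\nabla\Delta^{-1}F^i_\ell$.

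Finally, $K_\ell$ and $Q_\ell$ are the Fourier transforms of $m_\ell^2\operatorname{tr}\hat R$ and $m_\ell\hat R$. After the substitution $k\mapsto k/\ell$ and multiplication by $\ell^{\alpha-d}$, these functions form a bounded family in the Schwartz space. This is \eqref{e:kernel}.
\end{proof}

\begin{lemma}[The line integral]\label{l:line}
Under Assumption~\ref{a:spec} with $\alpha<1$, we have $\norm{Z_t-Z_s}_2\lesssim|t-s|^H$. The process $T^{-H}Z_{T\cdot}$ converges to $B^{H,\Sigma}$ in $C^\beta([0,1],\R^d)$ for every $\beta<H$, and its covariance converges as well.
\end{lemma}
\begin{proof}
A change of variables gives
\[
 T^{-2H}\E[Z_{Tt}Z_{Ts}^\tp]=\int\frac{(e^{itk\cdot v}-1)(e^{-isk\cdot v}-1)}{(k\cdot v)^2}\,T^{\alpha-d}\hat R(k/T)\,dk.
\]
The factor $T^{\alpha-d}\hat R(k/T)$ is $\lesssim|k|^{\alpha-d}$ and converges to $|k|^{\alpha-d}\Gamma(k/|k|)$. Since $\alpha<1$, the integral of $|k|^{\alpha-d}$ over $\{k\cdot v=w\}$ is a finite multiple of $|w|^{\alpha-1}$. So dominated convergence applies. The function $\Gamma$ is real, and therefore even, which identifies the limit as the covariance of $B^{H,\Sigma}$. The same domination gives the increment bound. Gaussianity and Kolmogorov's criterion then give tightness in $C^\beta$.
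\end{proof}

In the remaining lemmas both assumptions hold, $\kappa>0$, $\delta=1$ and $\alpha<2$.

\begin{lemma}[The tracer is ballistic]\label{l:ball}
For $2\le p<\infty$ and $t>0$ we have $\norm{I_t(F_\ell)}_p\lesssim\sqrt t\,\ell^{1-\alpha/2}$ and
\[
 \norm{Y_t}_p\lesssim\max\{t^{1/2},t^{1-\alpha/4}\}.
\]
\end{lemma}
\begin{proof}
The first bound combines Lemmas~\ref{l:div} and~\ref{l:block}. By stationarity, also $\norm{I_t(F_\ell)}_p\lesssim t\ell^{-\alpha/2}$. Use the first bound for $\ell\le\sqrt t$ and the second for $\ell>\sqrt t$, sum, and add the Brownian term.
\end{proof}

\begin{lemma}[Evaluation at the displacement]\label{l:disp}
Let $\gamma$ be admissible and $\eta>0$. Let $\xi$ be a smooth centered stationary Gaussian field with $\norm{\nabla\xi(0)}_2+\norm{\nabla^2\xi(0)}_2\le A$. Then
\[
 \norm{\xi(Y_h)-\xi(0)}_2\lesssim
 \begin{cases}A\,h^{1/2},&h\le1,\\ A\,h^{\gamma+\eta},&h\ge1.\end{cases}
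\]
\end{lemma}
\begin{proof}
For $\eta'>0$ let $S=\sup_y|\nabla\xi(y)|(1+|y|)^{-\eta'}$. Sobolev's inequality on unit cubes and a sum over the cubes give $\norm S_q\lesssim A$ for all sufficiently large $q$. We have
\[
 |\xi(Y_h)-\xi(0)|\le S\,|Y_h|\,(1+|Y_h|)^{\eta'}.
\]
Apply H\"older's inequality. For $h\le1$, Lemma~\ref{l:ball} gives the claim. For $h\ge1$ and $\eta'$, $1/q$ small, we need only a moment of $Y_h$ of order slightly above two. Interpolation between $\norm{Y_h}_2\lesssim h^\gamma$ and $\norm{Y_h}_4\lesssim h$ provides it.
\end{proof}

\begin{lemma}[Shifted blocks]\label{l:shift}
Let $\gamma$ be admissible and $N\ge0$. For $h\ge0$ and $G\in\{K_\ell,Q_\ell\}$,
\begin{equation}\label{e:along}
 \int_0^\infty\norm{G(X_u+vh)-G(vu+vh)}_2\,du\lesssim\ell^{\gamma-\alpha}(1+h/\ell)^{-N}.
\end{equation}
Moreover, for all $T>0$,
\[
 \norm{I_T(F_\ell(\cdot-vh))}_2\lesssim\sqrt T\,\Bigl(\ell^{(1-\alpha)/2}+\ell^{\gamma-\alpha}(1+h/\ell)^{-N}\Bigr).
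\]
\end{lemma}
\begin{proof}
Let $\mathcal A_u=\{|Y_u|\le|v|(u+h)/2\}$. On this event, the segment from $v(u+h)$ to $X_u+vh$ stays at distance at least $|v|(u+h)/2$ from the origin. By Lemma~\ref{l:ball} with $p$ large, $\Prob(\mathcal A_u^c)$ decays faster than any power of $1+u+h$. Hence \eqref{e:kernel} bounds the integrand in \eqref{e:along} by a constant times
\[
 \ell^{-\alpha-1}\Bigl(1+\frac{u+h}\ell\Bigr)^{-N-2}(1+u)^\gamma+\ell^{-\alpha}(1+u+h)^{-N-2}.
\]
Integrating over $u$ proves \eqref{e:along}.

For $f=F_\ell(\cdot-vh)$, the covariances in Theorem~\ref{t:var} are $K=K_\ell$ and $Q=Q_\ell(\cdot+vh)$. By \eqref{e:kernel}, and by \eqref{e:along} with $h=0$,
\[
 \int_0^\infty|\E K_\ell(X_u)|\,du\lesssim\ell^{1-\alpha}+\ell^{\gamma-\alpha}\lesssim\ell^{1-\alpha}.
\]
Thus $x=\norm{I_T(f)}_2$ satisfies
\[
 x^2\lesssim T\ell^{1-\alpha}+x\sqrt T\,\ell^{\gamma-\alpha}(1+h/\ell)^{-N}.
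\]
Solving this quadratic inequality gives the claim.
\end{proof}

\end{document}
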